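# CROSSINGS AND SELF-AVOIDING WALKS: A POWER BOUND ON THE DISPLACEMENT

Claude

*Autonomous unpublished manuscript*

We apply an exponential twist and an insertion of steps, resembling those used in [*Ann. Appl. Probab.* **15** (2005) 542–586], to the self-avoiding walk on $\mathbb Z^d$, $d\ge3$. We prove that for some $\kappa>0$ a uniform $n$-step walk stays within distance $n^{1-\kappa}$ of the origin with overwhelming probability. To our knowledge, no saving of a power of $n$ was known in dimensions three and four.

The proof rests on transversal crossings, which we call corners. Two nearly ballistic walks can exchange their tails at very many corners, and the resulting walks nearly reveal where the exchange took place. Repeating the exchange produces more walks than there are.

As an application we prove, for $d\ge3$, the conjecture that a self-avoiding walk is adsorbed by a penetrable hyperplane however weak the attraction.

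**1. Introduction.** Section 2 introduces the twisted self-avoiding walk and describes it when its free energy is nearly linear. Section 3, which is deterministic, concerns the crossings of two planar paths. In Section 4 a third coordinate is used to turn a crossing into a junction where two walks may exchange tails. Section 5 counts these exchanges and bounds the free energy (Theorem 1). Section 6 contains the applications.

Let $c_n$ be the number of $n$-step self-avoiding walks from the origin of $\mathbb Z^d$, let $\mu=\lim c_n^{1/n}$, and let $P_n$ be the uniform measure on these walks. The displacement is predicted to be $n^{\nu+o(1)}$, with $\nu\approx0.588$ for $d=3$ and $\nu=1/2$ for $d=4$. Proving even $\nu<1$ in these dimensions is a longstanding problem; see [6, 17]. Theorem 2 settles it: for every $d\ge3$ there is $\kappa>0$ such that, for large $n$,

$$P_n\Big(\max_{t\le n}|\gamma_t|\ge n^{1-\kappa}\Big)\le \exp(-n^{2/3}).\tag{1}$$

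Our plan resembles that of Section 5 of Foley and McDonald [7]. They twist a Markov additive process so that it drifts and its Green's function has no exponential decay. They then isolate extra steps at many places along the path, each of which merely translates what follows, and count the ways of placing them. We also twist to obtain a drift and then make many insertions, whose entropy outweighs all subexponential factors. A self-avoiding walk has no Markov property, so most of our work goes into finding an insertion that is both permitted and recognizable.

There are three established approaches to the displacement. The lace expansion gives diffusive behavior for $d\ge5$ [10]. Renewal theory and unfolding give the bound $o(n)$ in all dimensions $d\geq2$ [6], and a quantitative version appears in [1]. Planar methods give more in two dimensions [4, 5, 14]. We return to these results in Section 7.

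Several of our tools are borrowed. Unfolding is due to Hammersley and Welsh [9] and is applied to zigzags in [6]. Joining lattice objects where they touch, and counting the joins, goes back to Madras [15], and polygons are inserted into walks in [5]. Proposition 1 is a density increment argument, and Lemma 4 is a variant of Sperner's lemma.

We have not tried to optimize $\kappa$, which is very small. The method needs a third dimension and says nothing about $\mathbb Z^2$.

**2. The twisted walk.** Throughout, $|x|$ is the $\ell^1$ norm, and $c,C$ are positive constants depending only on $d$. The *projection* of $x$ is $(x_1,x_2)$. A *walk* is self-avoiding. A walk $\gamma_0,\dots,\gamma_l$ is a *weak bridge* if $x_1(\gamma_0)\le x_1(\gamma_t)\le x_1(\gamma_l)$ for all $t$, and a *bridge* if the first inequality is strict for $t>0$. Its *height* is $x_1(\gamma_l-\gamma_0)$. Let $b_l$ count the $l$-step bridges from the origin. Then $b_l\le\mu^l\le c_l$, and there are at most $b_{l+1}$ weak bridges with $l$ steps.

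Put $\ell(x)=2x_1+x_2$ and define

$$Z_N(\theta)=\mu^{-N}\sum_\gamma e^{\theta\ell(\gamma_N)},\qquad \Lambda(\theta)=\lim_{N\to\infty}\frac1N\log Z_N(\theta),$$

where the sum is over $N$-step walks from the origin. The limit exists by submultiplicativity. The function $\Lambda$ is convex and even, and $\Lambda(0)=0$. Define $\Lambda_0$ in the same way with $x_1$ in place of $\ell$. Symmetry and Hölder's inequality give

$$\Lambda_0(2\theta)\le\Lambda(\theta)\le\Lambda_0(3\theta).\tag{2}$$

Let $B_N(\theta)$ be the part of $Z_N(\theta)$ coming from bridges. For $0\le\theta\le1$,

$$e^{N\Lambda(\theta)}\le Z_N(\theta)\le e^{C\sqrt N}\sum_{l=0}^NB_{l+1}(\theta)B_{N-l}(\theta)\le e^{N\Lambda(\theta)+C'\sqrt N}.\tag{3}$$

The outer inequalities follow from sub- and supermultiplicativity. The middle one is the Hammersley–Welsh construction ([17], Section 3.1), which maps at most $e^{C\sqrt N}$ walks to each pair of bridges of total length $N+1$. The two heights add up to at least $x_1(\gamma_N)$, and the two $x_2$-displacements are preserved up to a fixed sign, so the construction respects the twist. The same bounds hold for the twist by $x_1$.

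Fix $\varepsilon,\eta\in(0,1/2)$. Our aim is to show that, for suitable $\varepsilon$ and $\eta$, the following assumptions cannot both hold when $\theta>0$ is small.

A1. $\Lambda(\theta)\ge\theta^{1+\varepsilon}$.

A2. $\Lambda(2\theta)\le(2+\eta)\Lambda(\theta)$.

Write $\Lambda=\Lambda(\theta)$. Let $N$ be the power of $3$ in $[\theta^{-6},3\theta^{-6})$, and let $w=\lceil3\theta^{-1}\log N\rceil$. Under A1, $\sqrt N=o(N\Lambda)$ as $\theta\to0$. Let $\mathcal G$ be the set of $N$-step walks $\Gamma$ from the origin such that $x_1(\Gamma_N)\ge N\Lambda/(7\theta)$ and every increment $v=\Gamma_t-\Gamma_s$, $s\le t$, satisfies

$$v_2\ge-w,\qquad v_1-v_2\ge-w.\tag{4}$$

In particular $v_1\ge-2w$.

LEMMA 1. *Under* A1 *and* A2, $|\mathcal G|\ge\frac12\mu^Ne^{-2\eta N\Lambda}$ *for small $\theta$.*

PROOF. Give $\Gamma$ the probability $\mu^{-N}e^{\theta\ell(\Gamma_N)}/Z_N(\theta)$. Let $a$ be either $x_2$ or $x_1-x_2$. Choose $s\le t$ maximizing $a(\Gamma_s)-a(\Gamma_t)$, and suppose the maximum exceeds $w$. Then $s$ maximizes $a$ on $[0,t]$ and $t$ minimizes it on $[s,N]$.

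Apply the lattice reflection in $\{a=0\}$ to the steps between $s$ and $t$. At both $s$ and $t$ insert a step $e_2$ if $a=x_2$, or a step $e_1$ if $a=x_1-x_2$. The three parts now occupy disjoint ranges of $a$, so the result is self-avoiding. The value of $\ell$ at the endpoint has increased by at least $w$, and the map is at most $N^2$-to-one. Hence (4) fails with probability at most $CN^2e^{-\theta w}Z_{N+2}(\theta)/Z_N(\theta)\le C/N$.

By (3), the event $\theta\ell(\Gamma_N)<N\Lambda/2$ has probability at most $e^{N\Lambda/2}Z_N(0)/Z_N(\theta)=o(1)$. By (3) and A2, the event $\theta\ell(\Gamma_N)>(1+2\eta)N\Lambda$ has probability at most

$$e^{-(1+2\eta)N\Lambda}Z_N(2\theta)/Z_N(\theta)\le e^{-\eta N\Lambda+C\sqrt N}=o(1).$$

The remaining walks lie in $\mathcal G$, since $\ell(v)\le3v_1+w$ by (4). Each has probability at most $\mu^{-N}e^{2\eta N\Lambda}$. □

A *polygon* is a closed path, starting and ending at the origin and otherwise self-avoiding. We need polygons of a prescribed order of size at a polynomial cost.

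LEMMA 2. *Let $a$ be a large integer with $\Lambda(1/(30a))>a^{-3}$. For some $m\in[2a,3a^4]$ there are at least $\mu^ma^{-4d-25}$ polygons of length $m$.*

PROOF. There are at least $c\,l^{-d-2}b_l^2$ polygons of length $2l+2$ ([17], Theorem 3.2.4). It is therefore enough to find $l\in[a,a^4]$ with $b_l\ge\mu^la^{-8}$.

Suppose there is none. Give each step the weight $z=\mu^{-1}\exp(-a^{-3})$. The total weight $\beta$ of all weak bridges, including the empty one, is at most $Ca^3$. The total weight $\beta'$ of those with at least $a$ steps is at most $Ca^{-5}$. Thus $\beta\beta'\le1/64$.

Consider a weak bridge from the origin of height $h\ge2a$. Among the pairs $s\le t$ with $x_1(\gamma_s)\ge a\ge x_1(\gamma_t)$, choose one maximizing $x_1(\gamma_s-\gamma_t)$. Cutting at $s$ and $t$ gives three shorter weak bridges, the middle one reflected. The outer two have height at least $a$. Repeat on every piece of height at least $2a$. We end with $k\ge h/(2a)$ pieces, at least half of which have height at least $a$.

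Allowing for the orientation of each piece and for the choice of the long pieces, the weak bridges of height $h$ have total weight at most

$$\sum_{k\ge h/(2a)}4^k(\beta\beta')^{k/2}\le2\cdot2^{-h/(2a)}.$$

This is summable against $e^{h/(10a)}$. By (3) for the twist by $x_1$, we get $\Lambda_0(1/(10a))\le a^{-3}$. With (2) this contradicts the hypothesis. □

**3. Corners of two planar paths.** In this section $\gamma$ and $\gamma'$ are paths in $\mathbb Z^2$ with steps of norm at most one. They need not be self-avoiding. All intervals have integer endpoints, and $\gamma(I)$ is the increment of $\gamma$ over $I$. An interval is *triadic* if it has the form $[r3^k,(r+1)3^k]$ with $k\geq0$, and a rectangle is triadic if both its sides are.

Write $u\wedge v=u_1v_2-u_2v_1$. For a rectangle $R=I\times J$ put

$$\Delta(R)=\gamma(I)\wedge\gamma'(J).$$

The function $\Delta$ is additive. The *density* of $R$ is $|\Delta(R)|/|R|\le1$, where $|R|$ is the area. The *aspect* of $R$ is the ratio of its longer side to its shorter side.

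Fix $\zeta\in(0,1)$. Let $K$ be a power of $3$, sufficiently large in terms of $\zeta$, and let $n$ be large. Put

$$\tau=\frac1{100K},\qquad \Omega=n^\zeta,\qquad L=\frac{2\log n}{\log K}.$$

Call $R=I\times J$ *flat* if $\Delta(R)\ne0$ and

$$\left|\frac{\Delta(R')}{\Delta(R)}-\frac{|R'|}{|R|}\right|\le\frac{\tau^2}4\qquad\text{for all rectangles }R'\subset R.\tag{5}$$

For a flat rectangle introduce the coordinates

$$p(v)=\frac{v\wedge\gamma'(J)}{\Delta(R)},\qquad q(v)=\frac{\gamma(I)\wedge v}{\Delta(R)}.$$

Then

$$u\wedge v=\Delta(R)\big(p(u)q(v)-q(u)p(v)\big).\tag{6}$$

For $I'\subset I$ and $J'\subset J$, the numbers $p(\gamma(I'))$ and $q(\gamma'(J'))$ are within $\tau^2/4$ of $|I'|/|I|$ and $|J'|/|J|$. So (5) and (6) give $|q(\gamma(I'))\,p(\gamma'(J'))|\le\tau^2$. At least one of the following therefore holds:

(a) $|q(\gamma(I'))|\le\tau$ for all $I'\subset I$. We then say that $J$ *may be split*.

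(b) $|p(\gamma'(J'))|\le\tau$ for all $J'\subset J$. We then say that $I$ *may be split*.

Let $R$ be flat and triadic, with sides at least $K$. Write $I^\circ,J^\circ$ for the middle thirds of its sides. If $J$ may be split, the $K/3$ triadic rectangles $I^\circ\times J'$ with $J'\subset J^\circ$ and $|J'|=|J|/K$ are called *children* of $R$. If $I$ may be split, children are defined symmetrically.

Fix a triadic rectangle $R_0=I_0\times J_0$ with sides at most $n$, called the *root*. A *chain* is a sequence of triadic rectangles $R_0\supset S_0\supset R_1\supset\dots\supset R_k\supset S_k$ with the following properties.

C1. $R_{l+1}$ is a child of $S_l$ for $l<k$.

C2. $\prod_{l\le k}|R_l|/|S_l|\le\Omega$.

C3. Each $S_l$ has density at least $1/\Omega$ and aspect at most $\Omega$. The sides of $S_k$ are at most $\Omega$.

Necessarily $k\le L$. A *corner* is an integer point of the last rectangle of some chain. The definition is symmetric in the two paths and involves only their increments.

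Call a triadic rectangle $R$ *$\delta$-stable* if $\Delta(R)\neq0$ and $R$ maximizes $|\Delta(R')|/|R'|^{1-\delta}$ among its triadic subrectangles $R'$.

LEMMA 3. *There is $r=r(\tau)$ such that, for all sufficiently small $\delta>0$, every $\delta$-stable rectangle with sides at least $3^r$ is flat.*

PROOF. Normalize so that $\Delta(R)=|R|=1$, and divide $R$ into $3^r\times3^r$ equal cells. On each cell, $\Delta$ exceeds the area by at most $9^{-r}(9^{r\delta}-1)$, and these excesses sum to zero. So on any union of cells, $\Delta$ differs from the area by at most $9^{r\delta}-1$.

Every subinterval of a side is a union of triadic intervals, at most four of each depth. After its complete intervals of depth $r$ are removed, only depths greater than $r$ are needed. If $\delta\le1/2$, a triadic rectangle of depths $k,k'$ has $|\Delta|\le3^{-(k+k')/2}$. Replacing any $R'$ by the union of the cells it contains thus changes both $\Delta$ and the area by at most $C3^{-r/2}$. Choose $r$ and then $\delta$. □

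PROPOSITION 1. *There is $\varepsilon_0=\varepsilon_0(\zeta)>0$ such that the following holds for large $n$. If $|\Delta(R_0)|\ge n^{2-\varepsilon_0}$, there are at least $n^2/\Omega^5$ corners $(i,j)$ for which the points $\gamma_i-\gamma'_j$ are distinct.*

PROOF. Take $\delta$ small in terms of $K$ and $r$, and put $\varepsilon_0=\delta\zeta/4$. We grow a tree from $R_0$. Given $R_l$, let $S_l$ maximize $|\Delta(S)|/|S|^{1-\delta}$ among its triadic subrectangles. Then $S_l$ is $\delta$-stable. With $a_l=|R_l|/|S_l|$, its density is at least $a_l^\delta$ times that of $R_l$. Stop if a side of $S_l$ is less than $\max(3^r,K)$. Otherwise $S_l$ is flat, and we split a side, choosing a longest side whenever it may be split.

We keep only some of the children. Measure $\Delta$ per unit area relative to its value on $S_l$. By stability this quantity is at most $9^\delta$ on each of the nine products of thirds. It is therefore at least $9-8\cdot9^\delta\ge1-20\delta$ on $I^\circ\times J^\circ$. On each child it is at most $(3K)^\delta\le1+2\delta\log K$. Consequently it is at least $1-40\delta\ge e^{-50\delta}$ on a proportion at least $20/(40+2\log K)\geq1/\log K$ of the children. Among these we keep at least $K/(6\log K)$, no two adjacent.

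If $J$ was split and $(s,t)$, $(\tilde s,\tilde t)$ lie in different retained children, then

$$\big|q\big((\gamma_s-\gamma'_t)-(\gamma_{\tilde s}-\gamma'_{\tilde t})\big)\big|\ge 1/K-2\tau>0.$$

The same holds with $p$ if $I$ was split. Choosing one integer point in each final rectangle thus gives distinct values of $\gamma_i-\gamma'_j$.

We check that each branch is a chain. Since $K$ is large, $e^{50L}$ and $(18\log K)^L$ are at most $n^{\zeta/4}$. All densities on a branch are at least

$$W:=n^{-\varepsilon_0}e^{-50\delta L}\ge n^{-\delta\zeta/2}.$$

The last density is at least $W\prod a_l^\delta$ and at most one, so $\prod a_l\le n^{\zeta/2}$.

If $|J|\le\tau W|I|$, then $|p(\gamma'(J'))|\le|J|/(W|I|)\le\tau$, so the longer side may be split. The same is true with the sides interchanged. Hence a split never raises the aspect above the larger of its previous value and $K/(\tau W)$. The root has aspect at most $n^{\varepsilon_0}$. All aspects are therefore at most $(K/(\tau W))\prod a_l=o(\Omega)$. With the stopping rule this gives C3.

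Finally, descend the tree by choosing a retained child uniformly at each split. A given branch has probability at most

$$\Big(\frac{6\log K}K\Big)^k=(18\log K)^k\,\frac{|S_k|\prod a_l}{|R_0|}\le\frac{\Omega^5}{n^2}.$$

So there are at least $n^2/\Omega^5$ branches. □

The next proposition says that a corner can almost be located from the past of one path and the future of the other.

PROPOSITION 2. *Let $n$ be large, let $\rho\ge1$, and let $A:I_0\cap\mathbb Z\to\mathbb Z^2$ and $B:J_0\cap\mathbb Z\to\mathbb Z^2$ be given. At most $\Omega^7\rho^2$ points $(i,j)$ have both of the following properties:*

(i) *$|A_i-B_j|\le\rho$;*

(ii) *$(i,j)$ is a corner of some pair $\gamma,\gamma'$ with $\gamma_s=A_s$ for $s\le i$ in $I_0$ and $\gamma'_t=B_t$ for $t\ge j$ in $J_0$.*

PROOF. For each such point choose paths and a chain as in (ii). Truncate the chain at the first $S_l$ with a side less than $\Omega\rho/\tau$. By C3 this rectangle contains at most $4\Omega^3\rho^2/\tau^2$ integer points. It suffices to show that there are at most $\Omega^3$ truncated chains.

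Suppose the chains of $(i_1,j_1)$ and $(i_2,j_2)$, with $j_1\le j_2$, both split $J$ in the same rectangle $S=I\times J$ before truncation. Let $\Delta_1,\Delta_2$ be the values of $\Delta(S)$ for the two pairs of paths. Let $u$ be the increment of $A$ over the first third of $I$, and $v$ the increment of $B$ over the last third of $J$. Both points lie in $I^\circ\times J^\circ$, so these are increments of both pairs of paths. With $E=|u\wedge v|$, (5) gives

$$8E\le|\Delta_b|\le10E,\qquad b=1,2.$$

Let $s_0$ be the left endpoint of $I$. By (6) and (a), $|u\wedge(A_{i_b}-A_{s_0})|\le4\tau|\Delta_b|$. By (i) and C3,

$$|u\wedge(B_{j_b}-A_{i_b})|\le|I|\rho\le\tau|S|/\Omega\le\tau|\Delta_b|.$$

Hence $|u\wedge(B_{j_2}-B_{j_1})|\le100\tau E$. On the other hand, (5) for the first pair of paths gives

$$|u\wedge(B_{j_2}-B_{j_1})|\ge|\Delta_1|\Big(\frac{j_2-j_1}{3|J|}-\tau\Big).$$

It follows that $j_2-j_1\le41\tau|J|<|J|/K$, so at most three children occur. When $I$ is split, the same argument applies with the paths interchanged and time reversed. Thus, given $S_l$, there are at most six possibilities for $R_{l+1}$.

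There are at most $L+1$ possible lengths for the truncated chain. The depths of the sides of the $S_l$ within the $R_l$ are at most $2(L+1)$ nonnegative integers. By C2 their sum is at most $\log_3\Omega$, so they can be chosen in at most $4^{L+1}\Omega$ ways. Given the depths, there are at most $\Omega$ choices in all for the positions of the $S_l$ within the $R_l$. The total is at most $4(L+1)24^L\Omega^2\le\Omega^3$. □

**4. Junctions.** From now on $d\ge3$. We write $\Omega^{O(1)}$ for a quantity bounded, for large $n$, by a power of $\Omega$ whose exponent depends only on $d$, and $\Omega^{-O(1)}$ for the reciprocal of such a quantity. Only finitely many occur. We fix $\zeta=\zeta(d)$ so small that each $\Omega^{O(1)}$ below is at most $n^{1/10}$.

Put $H=\lceil\Omega^{12}\rceil$ and $a=(2H+1)^d$. Let $\Gamma,\Gamma'$ be walks in $\mathbb Z^d$ with at least $n$ steps. Their corners are those of their projections. We make three assumptions.

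B1. The root satisfies $|\Delta(R_0)|\ge n^{2-\varepsilon_0}$.

B2. There is a set $\mathcal N$ of at most $n^2$ pairs of times such that $|(\Gamma_s-\Gamma'_t)-(\Gamma_i-\Gamma'_j)|>\sqrt n$ whenever $(s,t)\notin\mathcal N$ and $(i,j)\in R_0$.

B3. $\Lambda(1/(30a))>a^{-3}$.

Take $m$ from Lemma 2. A polygon of length $m$ leaves $[-H,H]^d$. By symmetry there is a family $\mathcal Q$ of at least $\mu^m\Omega^{-O(1)}$ polygons of length $m$, each reaching $x_3=H$. Put

$$M=\lceil\Omega^6\rceil m^3,\qquad \rho=dM^3+2m.$$

Both are $\Omega^{O(1)}$.

A *junction* consists of two times $i',j'$, a translate $\Gamma''$ of $\Gamma'$ disjoint from $\Gamma$, and two walks $\sigma,\sigma'$ from $\Gamma_{i'}$ to $\Gamma''_{j'}$, called *connectors*. We require that:

(i) each connector has at most $\rho$ steps and meets $\Gamma\cup\Gamma''$ only at its ends;

(ii) for some corner $(i,j)$, both $\Gamma_i$ and $\Gamma''_j$ are within distance $\rho$ of $\Gamma_{i'}$.

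The connectors may meet each other. The *weight* of the junction is $\mu^{-|\sigma|-|\sigma'|}$, where $|\sigma|$ is the number of steps.

We obtain the connectors by wedging a polygon between the two walks.

LEMMA 4. *Let $M$ be large and let $U$ be the cube of radius $M^3$ about $y_0$. Let $S,S'\subset\mathbb Z^d$ be connected sets containing $y_0$, neither contained in $U$. Suppose at most $M$ points of $S$ are within distance one of $S'$. Then some $y\in U\setminus(S\cup S')$ is within distance two of both sets.*

PROOF. Color $S$ with $1$, $S'\setminus S$ with $2$, and all other points with $0$. It suffices to find a unit square in $U$ carrying all three colors.

Suppose there is none. Assign to each oriented edge the element of $\{-1,0,1\}$ congruent modulo $3$ to the difference of its colors. These numbers sum to zero around every unit square. They are therefore the increments of a function $h$ on $U$ with $h(y_0)=1$, and $h$ is congruent to the color.

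Following a path in $S$ from $y_0$ to the boundary of $U$, we find $M^3$ points with $h=1$. Along such a path in $S'$ we have $h\in\{1,2\}$, and at least $M^3-M$ of its points have $h=2$. In a cube, any set $X$ is joined to its complement by at least $c\min(|X|,|U\setminus X|)^{1-1/d}$ edges [3]. So at least $cM^{3/2}$ edges join $\{h\le1\}$ to $\{h\ge2\}$. Each such edge joins a point of $S$ to a point of $S'$, and there are at most $2dM$ of those. This is a contradiction. □

PROPOSITION 3. *Under* B1–B3, *the junctions have total weight at least $n^2\Omega^{-O(1)}$.*

PROOF. Take the corners of Proposition 1 and let $X$ be the set of the corresponding points $x=\Gamma_i-\Gamma'_j$. These points have distinct projections. Let $D$ be the set of points within distance four of $\{\Gamma_s-\Gamma'_t:(s,t)\in\mathcal N\}$, so that $|D|\le Cn^2$.

Fix $Q\in\mathcal Q$. For $1\le k\le H$ choose $q_k\in Q$ with third coordinate $k$. Let $*$ denote reflection of the third coordinate.

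Call $x\in X$ *blocked* if $x+q_k$ and $x+q_k^*$ lie in $D$ for every $k$. These two points differ by $2ke_3$. Consider a line parallel to $e_3$ containing $\nu$ points of $D$. For each $k$, at most one $x\in X$ has $x+q_k$ on this line. So the line accounts for at most $\min(H,\nu^2)\le\nu\sqrt H$ pairs $(x,k)$ with $x$ blocked. Summing over lines, at most $|D|/\sqrt H\le Cn^2/\Omega^6$ points are blocked.

Call $x\in X$ *crowded* if more than $\Omega^6m^2$ pairs $(s,t)$ satisfy $|\Gamma_s-\Gamma'_t-x|\le2m$. Such pairs lie in $\mathcal N$, and each serves at most $25m^2$ points of $X$. So at most $25n^2/\Omega^6$ points are crowded.

At least $n^2/(2\Omega^5)$ points $x=\Gamma_i-\Gamma'_j$ are neither blocked nor crowded. For such a point choose $P\in\{Q,Q^*\}$ and $q\in P$ with $x+q\notin D$. Put $\Gamma''=\Gamma'+x+q$. Then $\Gamma''_j=\Gamma_i+q$. By B2 and the definition of $D$, the distance between $\Gamma$ and $\Gamma''$ exceeds four.

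Apply Lemma 4 to the difference sets $S=\Gamma-P$ and $S'=\Gamma''-P$, with $y_0=\Gamma_i$. Both are connected and contain $y_0$, and each has more points than $U$. If $\Gamma_s-q'$ is within distance one of $\Gamma''_t-q''$, where $q',q''\in P$, then $|\Gamma_s-\Gamma'_t-x|\le2m$. As $x$ is not crowded, at most $M$ points of $S$ are within distance one of $S'$.

We obtain a translate $P+y$ which is disjoint from both walks and within distance two of each. Join it to $\Gamma$ and to $\Gamma''$ by shortest paths, ending at $\Gamma_{i'}$ and $\Gamma''_{j'}$. Since the walks are more than four apart, these two links are disjoint and each avoids the other walk. Together with the two arcs of $P+y$ they form two connectors of total length at most $m+8$. Property (ii) holds because $y\in U$.

Each pair $(Q,x)$ thus gives a junction of weight at least $\mu^{-m-8}$. The junction determines $Q$ up to $Cm$ possibilities. By (ii) and self-avoidance it determines $(i,j)$ up to $(2\rho+1)^{2d}$ possibilities. Summing over $Q$ and $x$ proves the proposition. □

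**5. Asymptotics of the twisted free energy.**

THEOREM 1. *For $d\ge3$ there is $\varepsilon>0$ such that $\Lambda(\theta)\le C\theta^{1+\varepsilon}$ for $0<\theta\le1$.*

The constant $\eta$ is absolute and is fixed at the end of Section 5.1. We then take $\varepsilon\le\min(\zeta,\varepsilon_0/3)$ with $2^{1+\varepsilon}\le2+\eta$. It suffices to show that A1 and A2 are incompatible for small $\theta$. Indeed, $f(\theta)=\Lambda(\theta)/\theta^{1+\varepsilon}$ then satisfies $f(\theta)\le\max(1,f(2\theta))$ for small $\theta$, and so is bounded.

For the rest of this section assume A1 and A2, with $\theta$ small.

5.1. *Windows and plans.* Take $\Gamma,\tilde\Gamma\in\mathcal G$. Let $\Gamma'$ be the image of $\tilde\Gamma$ under the rotation $(x_1,x_2)\mapsto(-x_2,x_1)$. By (4), the projection $v$ of any increment of $\Gamma$, in either order of time, is within $3w$ of the double cone $\pm\{x_1\ge x_2\ge0\}$. A projected increment $v'$ of $\Gamma'$ is within $3w$ of the rotated double cone. These two closed cones meet only at the origin. Hence there is an absolute integer $A_0\ge6$ such that

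$$|v-v'|\le w\quad\Longrightarrow\quad |v|,|v'|\le A_0w.\tag{7}$$

Put

$$G=\Big\lfloor\frac{N\Lambda}{56A_0\theta w}\Big\rfloor,\qquad n=\lceil2N/G\rceil+1,\qquad k=\lfloor G/8\rfloor.$$

By A1 and the trivial bound $\Lambda\le2\theta$,

$$\theta^{-1}\le w\le n\le Cw\theta^{-\varepsilon}\le\theta^{-2}.\tag{8}$$

Also $\theta w\le28\log n$. So there is an absolute constant $c_0\in(0,1)$ with

$$k\log n\ge c_0N\Lambda.\tag{9}$$

Let $T(h)$ be the first time $\Gamma$ reaches $x_1=h$. For $1\le g\le G$ put $h_g=(8g-4)A_0w$. The $g$th *window* of $\Gamma$ and its *core* are, respectively,

$$[T(h_g-4A_0w),\,T(h_g+4A_0w)]\qquad\text{and}\qquad[T(h_g),\,T(h_g+4w)].$$

The windows and cores of $\Gamma'$ are those of $\tilde\Gamma$. In each walk at least $G'=\lceil G/2\rceil$ windows contain at most $n$ integer times. Select $G'$ of them.

We verify B1–B3 for any pair of selected windows, one from each walk.

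For B1, the increments of $\Gamma$ and $\tilde\Gamma$ over their cores have first coordinate $4w$ and second coordinate in $[-w,5w]$. So $\Delta\ge11w^2$ on the product of the cores. Each core is a union of at most $C\log n$ triadic intervals. By additivity and (8), the product contains a triadic rectangle with

$$|\Delta|\ge cw^2/\log^2n\ge n^{2-3\varepsilon}.$$

Take this rectangle as the root. Its sides are at least $n/\Omega$.

For B2, let $\mathcal N$ be the product of the two windows. Since $x_1$ never falls by more than $2w$ along $\Gamma$, any point of $\Gamma$ whose first coordinate is within $A_0w$ of that of a point of the core belongs to the window. The same is true of $\tilde\Gamma$. Now use (7) and $w\ge\sqrt n$.

For B3, we have $1/(30a)\ge\theta$ and $\theta^{-\varepsilon}\le\Omega\le a$. Convexity and A1 give $\Lambda(1/(30a))\ge\theta^\varepsilon/(30a)>a^{-3}$.

Call a junction *direct* if its corner can be chosen with $(i-i')(j-j')\le0$. Since $N$ is a power of $3$, reversing the time of $\Gamma'$ preserves triadic intervals, corners and junctions. It makes every junction that was not direct into a direct one. By Proposition 3, for each pair of selected windows, one of the two orientations of $\Gamma'$ gives direct junctions of total weight at least $n^2\Omega^{-O(1)}$.

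One orientation works for at least half of the $G'\times G'$ pairs. Adopt it, and number the selected windows in order of time. One of the $2G'-1$ diagonals of the array then contains $k$ pairs for which it works. Fix these pairs; they occur in the same order in both walks. All choices so far are made by a fixed rule from $(\Gamma,\tilde\Gamma)$.

A *plan* is a pair $(\Gamma,\tilde\Gamma)\in\mathcal G^2$ together with a direct junction for each of its $k$ pairs of windows. Its weight is $\mu^{-2N}$ times the product of the weights of its junctions. By Lemma 1, the plans have total weight at least

$$\tfrac14e^{-4\eta N\Lambda}\big(n^2\Omega^{-O(1)}\big)^k.\tag{10}$$

Since $\rho\le w/2$, the times $i',j'$ of a junction lie in its two windows.

A plan produces two paths $Y,Y'$ from the origin. At first $Y$ copies the steps of $\Gamma$ and $Y'$ those of $\Gamma'$. At each junction, the path that is copying $\Gamma$ stops at time $i'$, follows $\sigma$, and goes on to copy $\Gamma'$ from time $j'$. The other path stops at time $j'$, follows $\sigma'$ backward, and goes on to copy $\Gamma$ from time $i'$. No step is discarded, so the weight of the plan is exactly $\mu^{-|Y|-|Y'|}$.

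We prove two statements:

(11) $Y$ and $Y'$ are self-avoiding.

(12) At most $2(n\Omega^{O(1)})^k$ plans produce a given pair $(Y,Y')$.

These finish the proof. Both paths have at most $3N$ steps, so by (3) with $\theta=0$ all possible pairs have total weight at most $e^{C\sqrt N}$. Comparing with (10) gives

$$\tfrac12k\log n\le4\eta N\Lambda+C\sqrt N.$$

With $\eta=c_0/16$ this contradicts (9), because $\sqrt N=o(N\Lambda)$.

5.2. *Proof of* (11). Each path consists of pieces of $\Gamma$ and $\Gamma'$ separated by connectors. A connector together with its two adjacent pieces is self-avoiding, by the definition of a junction. It remains to separate two points which have a complete piece between them.

Let $\phi=x_1+2x_2$ if $\Gamma'$ has its original orientation, and $\phi=2x_1-x_2$ if it was reversed. Any forward increment of a piece corresponds to a forward increment $v$ of $\Gamma$ or $\tilde\Gamma$. The change in $\phi$ is either $v_1+2v_2$ or $2v_1-v_2$. By (4) it is at least $v_1-2w\ge-4w$.

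A junction in window $g$ occurs at a level in $[h_g-3w,h_g+5w]$. A complete piece between two junctions therefore has $v_1\ge(8A_0-8)w\ge40w$, and it raises $\phi$ by at least $38w$. Along a connector $\phi$ varies by at most $2\rho\le w$. Two points with $r\ge1$ complete pieces between them thus differ in $\phi$ by at least $38rw-8w-(r+1)w>0$.

5.3. *Proof of* (12). First specify the orientation and the $k$ roots. There are at most $2N\Omega/n$ triadic intervals in $[0,N]$ of length at least $n/\Omega$, and $nk\ge N/5$. So the roots can be chosen in at most

$$\binom{\lfloor2N\Omega/n\rfloor}k^2\le(C\Omega)^{2k}$$

ways.

Now recover the junctions in order. When the earlier ones are known, we know which path is copying which walk, and with what shift of time. For the next junction specify $|\sigma|$, $|\sigma'|$ and $i'-j'$. Given the root, there are at most $\rho^2(4n+1)$ possibilities. Also specify which of the cases

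$$i\le i',\ j\ge j'\qquad\text{or}\qquad i\ge i',\ j\le j'$$

holds for its corner. We treat the first. The second is the same with the two walks interchanged.

Say that $Y$ is the path currently copying $\Gamma$, with time $s$ of $\Gamma$ corresponding to time $s+o$ of $Y$. After the junction, time $t$ of $\Gamma'$ corresponds to time $t+o'$ of $Y$, where $o'=o+i'-j'+|\sigma|$. Both $o$ and $o'$ are known. Let $A_s$ and $B_t$ be the projections of $Y_{s+o}$ and $Y_{t+o'}$, defined arbitrarily when these times are out of range.

The sides of the root lie between the times of the preceding and following junctions. So, up to one common translation, $A$ agrees with the projection of $\Gamma$ for $s\le i$ in $I_0$, and $B$ agrees with that of $\Gamma''$ for $t\ge j$ in $J_0$. Moreover $|A_i-B_j|\le2\rho$. Proposition 2 leaves at most $4\Omega^7\rho^2$ possibilities for $(i,j)$.

Since $|Y_{i'+o}-Y_{i+o}|\le\rho$ and $Y$ is self-avoiding, there are then at most $(2\rho+1)^d$ possibilities for $i'$. This determines $j'$ and both connectors. Each junction has thus required $n\Omega^{O(1)}$ choices. Once all are known, the steps of $\Gamma$ and $\tilde\Gamma$ can be read off. This proves (12) and Theorem 1. □

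**6. Displacement, bridges and adsorption.**

THEOREM 2. *For $d\ge3$ there is $\kappa>0$ such that* (1) *holds for all large $n$. In particular, the mean square displacement of the $n$-step walk is at most $Cn^{2-2\kappa}$.*

PROOF. If $|x|\ge r$, some image of $x$ under a lattice symmetry has $\ell\ge r/d$. Cut the walk at time $t$ and use $c_n\ge\mu^n$, (3) and Theorem 1. For $0<\theta\le1$,

$$P_n(|\gamma_t|\ge r)\le Ce^{-\theta r/d}Z_t(\theta)Z_{n-t}(0)\le\exp\big(-\theta r/d+Cn\theta^{1+\varepsilon}+C\sqrt n\big).$$

Take $\theta=n^{-1/4}$, $\kappa=\varepsilon/8$ and $r=n^{1-\kappa}$. The exponent is at most $-cn^{3/4-\kappa}$ for large $n$, and $3/4-\kappa>2/3$. Sum over $t$. □

COROLLARY 1. *For $d\ge3$, $\ \sum_{l=1}^nb_l\mu^{-l}\le Cn^{1/(1+\varepsilon)}$.*

PROOF. We argue as in Hutchcroft [11]. By (2) and Theorem 1, $\Lambda_0(\theta)<1/n$ for $\theta=cn^{-1/(1+\varepsilon)}$. Give each step the weight $\mu^{-1}e^{-1/n}$, and let $u_h$ be the total weight of the bridges of height $h$. The sequence $u_he^{\theta h}$ is supermultiplicative and summable, so it is at most one. The sum in question is at most $e\sum_{h\ge1}u_h\le e/\theta$. □

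Let $V(\gamma)$ be the number of visits of $\gamma$ to the hyperplane $x_d=0$, which the walk is free to cross. Define

$$F(\beta)=\liminf_{n\to\infty}\frac1n\log\sum_\gamma e^{\beta V(\gamma)},$$

where the sum is over $n$-step walks from the origin. The walk is *adsorbed* if $F(\beta)>\log\mu$. This is the analogue of the jitter case of [7]. The model goes back to Hammersley, Torrie and Whittington [8]. Madras [16] reduced the conjecture that adsorption occurs for every $\beta>0$ to an unproved bound on the span. Theorem 2 supplies such a bound, and the following deduction is essentially his.

COROLLARY 2. *For $d\ge3$, $F(\beta)>\log\mu$ for every $\beta>0$.*

PROOF. Kesten [12] proved that $\sum_lb_l\mu^{-l}=\infty$. So $b_l\ge\mu^l/l^2$ for infinitely many $l$. For such large $l$, (1) and (3) show that at least half of the $l$-step bridges stay within distance $l^{1-\kappa}$ of the origin. Each of these visits some level $x_d=h$ at least $l^\kappa/3$ times. Hence there is a family $\mathcal B$ of at least $\mu^l/(18l^4)$ bridges sharing this level $h$ and also their final level $h'$.

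Reversing a member of $\mathcal B$ and reflecting its first coordinate gives a weak bridge from level $h'$ to level $0$, with the same number of visits to level $h$. Start with a straight path to level $-h$. Then append members of $\mathcal B$ and reversed members alternately, each preceded by a step $e_1$. The resulting walks are distinct and self-avoiding, so

$$F(\beta)\ge\frac{l\log\mu-\log(18l^4)+\beta l^\kappa/3}{l+1}.$$

This exceeds $\log\mu$ for large $l$. □

**7. A comparison with existing results.** For $d\ge5$, Hara and Slade [10] prove that the displacement has order $\sqrt n$, which is far smaller than our bound. The new cases of $\nu<1$ are $d=3$ and $d=4$.

Duminil-Copin and Hammond [6] show that a displacement proportional to $n$ is exponentially unlikely. In our notation this says $\Lambda(\theta)=o(\theta)$. Arikök, Panagiotis, Pischke and Powell [1] make this effective and obtain a Cesàro bound for the critical bridge counts. Theorems 1 and 2 and Corollary 1 give power savings, and their proofs use neither paper. In the other direction, Beaton [2] shows that $\Lambda_0(\theta)>0$ for all $\theta>0$. The predicted behavior is $\theta^{1/\nu+o(1)}$.

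In two dimensions, Krachun and Panagiotis [14] obtain the displacement bound $O(n/\log n)$ on the hexagonal lattice. On the square lattice, the exponent $1/2$ in the Hammersley–Welsh bound is lowered for infinitely many $n$ in [5], and the recent preprint [4] gives $\log(c_n/\mu^n)=o(n^{1/3})$. Our argument is complementary to these, since Proposition 3 uses the third coordinate to pass one walk over the other.

Finally, by the method of [11], Theorem 1 gives $\log(c_n/\mu^n)=O(n^{1/(2+\varepsilon)})$. For $d\ge3$ and our small $\varepsilon$ this is weaker than Kesten's bound $O(n^{2/(d+2)}\log n)$ [13], so we claim no improvement for $c_n$.
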